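\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\hh}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\cc}{\mathcal C}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\ray}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\sq}{\enspace$\square$\medskip}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\sl Proof. }}

\begin{document}

\centerline{\LARGE\bf Characteristic cycles and the index theorem}
\vskip 3mm
\centerline{\LARGE\bf for quantum tori.}
\vskip 8mm
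\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We attach a characteristic cycle to every holonomic module over a quantum torus of rank $2n$ whose parameter is not a root of unity. It is a balanced Lagrangian fan in $\R^{2n}$. We prove the $q$-difference analogue of Kashiwara's index theorem: the Euler form of any two holonomic modules is $(-1)^n$ times the tropical intersection number of their cycles. No regularity, transversality or properness is assumed. We then show that the characteristic cycle identifies the rational numerical Grothendieck group of the holonomic category with the space of {\it all} Lagrangian tropical cycles. In particular, every holonomic system of $q$-difference equations is numerically equivalent to a rational combination of products of one-variable equations with at most three terms. The proof of this uses the homology of the discrete group $Sp_{2n}(\Q)$.
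\end{abstract}

\centerline{\sf Table of Contents}\smallskip
\begin{center}\parbox{105mm}{\footnotesize\bf
1. Introduction\\
2. Holonomic modules and Lagrangian cycles\\
3. Generic rank\\
4. The index theorem\\
5. The numerical Grothendieck group\\
6. Locally finite modules\\
7. Appendix: Homology of reductive groups over $\Q$}
\end{center}

\section{Introduction.}

We study holonomic modules over a quantum torus $\hh$ of rank $2n$, that is, holonomic systems of linear $q$-difference equations in $n$ variables. Baranovsky, Evens and Ginzburg [BEG, \S2] classified the simple ones that are locally finite over a commutative subtorus of rank $n$. Those modules play the role of $\delta$-functions; the equations of basic hypergeometric series and Jackson integrals are not among them. For the whole holonomic category our model is the theory of $D$-modules. There, a holonomic module has a characteristic cycle, this cycle computes indices, and such cycles span all conic Lagrangian cycles, cf.\ [Ka]. We prove the corresponding three statements for $\hh$.

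In \S2 we attach to a holonomic module $M$ a weighted Lagrangian fan $\CC(M)$. In \S3 we show that it computes the rank of $M$ over every commutative subtorus of rank $n$, and that it is balanced.

In \S4 we prove the index formula
$$\sum\nolimits_i(-1)^i\dim\Ext^i_\hh(M,M')=(-1)^n\,\CC(M)\cdot\CC(M').$$
We deduce that $\CC$ commutes with convolution by any holonomic kernel. In contrast with $D$-modules, no non-characteristic hypothesis is needed.

In \S5 we prove that $\CC$ is an isomorphism from the rational numerical Grothendieck group onto the space of Lagrangian tropical cycles, and we give explicit generators. The vanishing theorem for group homology used there is proved in the Appendix. In \S6 we characterize the category of [BEG, \S2] by its cycles: they are the multiples of a single linear subspace.

The theory of holonomic $q$-difference systems, including the finiteness theorems, is due to Sabbah [Sa], following Aomoto [Ao]. The fan underlying $\CC(M)$ is the top-dimensional part of the invariant of Brookes and Groves [BG]; see [Wa] for its polyhedrality and [Br] for the Lagrangian property. Balancing can also be derived from the theory of tropical ideals [MR]. For index formulas in one variable see [RoS], and for conjectures relating $q$-difference modules to Lagrangian subvarieties see [Kon, \S6]. To our knowledge the main results, Theorems 4.1 and 5.1, are new for $n\ge2$.

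\section{Holonomic modules and Lagrangian cycles.}

Let $V$ be a lattice of rank $2n$ with a non-degenerate skew form $\omega:V\times V\to\Z$, not necessarily unimodular. Fix $q\in\C^*$, not a root of unity. The quantum torus $\hh=\hh(V)$ has a basis $e^v$, $v\in V$, with
$$e^ue^v=q^{\omega(u,v)}e^{u+v}.$$
For a sublattice $U$, let $\hh(U)$ be the span of the $e^u$, $u\in U$. We call $U$ {\it Lagrangian} if it is saturated, isotropic and of rank $n$. In that case $\hh(U)$ is commutative, and $\rk_UM$ denotes the rank of $M$ over it. Right modules are left modules for the form $-\omega$, so everything below applies to them too.

Choose a basis of $V$, and let $\hh_d$ be spanned by the $e^v$ with $v$ of word length $\le d$. If a finite-dimensional subspace $M_0$ generates $M$, then $\dim\hh_dM_0$ is a polynomial in $d$ for $d\gg0$. The module is {\it holonomic} if this polynomial is $O(d^n)$. We use the following standard consequences of Bernstein's inequality and of the fact that $\hh$ is simple, Auslander regular and Cohen--Macaulay; see [Sa], [MP], [Br].

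\begin{itemize}
\item[(H1)] Holonomic modules form a Serre subcategory. They are cyclic and have finite length.
\item[(H2)] If $M=\bigcup F_d$, with $\hh_1F_d\subset F_{d+1}$ and $\dim F_d=O(d^n)$, then $M$ is holonomic.
\item[(H3)] For holonomic $M$ one has $\Ext^i(M,\hh)=0$ for $i\ne n$. The right module $M^\vee=\Ext^n(M,\hh)$ is holonomic, and $M^{\vee\vee}=M$.
\end{itemize}

\st{Tropical cycles.} Put $N=\Hom(V,\Z)$. The form $\omega$ makes $N_\Q$ symplectic. For a rational cone $\sigma\subset N_\R$ put $N_\sigma=N\cap\R\sigma$ and $V_\sigma=V\cap\sigma^\perp$. A {\it tropical $k$-cycle} is a finite rational fan, taken up to subdivision, with weights $m_\sigma\in\Q$ on its $k$-dimensional cones. The weights must be {\it balanced}: for each cone $\tau$ of dimension $k-1$,
$$\sum\nolimits_{\sigma\supset\tau}m_\sigma n_\sigma=0\quad\mbox{in }(N/N_\tau)_\Q,$$
where $n_\sigma$ is the generator of $N_\sigma/N_\tau$ pointing into $\sigma$. Two $n$-cycles have the intersection number
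$$Z\cdot Z'=\sum m_\sigma m'_{\sigma'}\,[N:N_\sigma+N_{\sigma'}],\eqno(2.1)$$
the sum being over the pairs with $\sigma\cap(\sigma'+\eta)\ne\emptyset$, for a fixed generic $\eta\in N_\R$. More generally, there is a commutative and associative intersection product, satisfying the projection formula, see [FS], [AR]. We write $\LL$ for the $\Q$-vector space of $n$-cycles whose cones span Lagrangian subspaces.

The lattice can be removed from these definitions. Orient $\sigma$, and record its weight as the polyvector $z_\sigma=m_\sigma\,b_1\wedge\dots\wedge b_k$, where $b_1,\dots,b_k$ is a positive basis of $N_\sigma$. Balancing says that the chain $\sum[\sigma]\otimes z_\sigma$ has zero boundary. In this form, a change of lattice only multiplies (2.1) by a positive constant.

\st{Initial modules.} For $\xi\in N_\R$ and $a=\sum c_ve^v$, let $\ini_\xi a$ be the sum of the terms on which $\xi(v)$ is minimal. This operation is multiplicative. For a subspace $I\subset\hh$, let $\ini_\xi I$ be the span of the initial forms of its elements. If $I$ is finite-dimensional, then $\dim\ini_\xi I=\dim I$.

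\st{Lemma 2.2} (cf.\ [BG], [Br], [Wa]). {\it Let $M=\hh/I$ be holonomic. There is a finite complete rational fan such that $\ini_\xi I$ is constant on the relative interior of each cone $\sigma$. On that set
$$\hh/\ini_\xi I=\hh\otimes_{\hh(V_\sigma)}M_\sigma\eqno(2.3)$$
for a cyclic $\hh(V_\sigma)$-module $M_\sigma$. If $M_\sigma\ne0$, then $\dim\sigma\le n$. If moreover $\dim\sigma=n$, then $M_\sigma$ is finite-dimensional and $\sigma$ is Lagrangian.}

\pf Let $\Delta$ be the simplex whose vertices are $0$ and a basis of $V$. Let $S_d$ be spanned by the $e^v$, $v\in d\Delta$. Then $S=\bigoplus S_d$ is a skew polynomial ring in $2n+1$ variables, and $J=\bigoplus(I\cap S_d)$ is a graded left ideal. Only finitely many monomial ideals have the same Hilbert function as $J$, see [Ma]. Passing to leading monomials, we find $d_0\ge1$ such that every graded left ideal with this Hilbert function is generated in degrees $\le d_0$. This applies to $\bigoplus\ini_\xi(I\cap S_d)$, for all $\xi$.

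Each element of $I$ is a monomial times an element of some $I\cap S_d$. Hence $\ini_\xi I$ is generated by $\ini_\xi(I\cap S_{d_0})$. This space depends only on the signs of the numbers $\xi(u-u')$, for $u,u'\in d_0\Delta\cap V$. We take the fan cut out by the corresponding hyperplanes. The relative interior of $\sigma$ contains a $\xi$ with kernel exactly $V_\sigma$. So $\ini_\xi I$ is graded by $V/V_\sigma$, which gives (2.3).

The image of $S_d$ in $\hh/\ini_\xi I$ has dimension at most $\dim S_d/(I\cap S_d)=O(d^n)$. If $\dim M_\sigma\ge s$, then by (2.3) this dimension is at least $cs\,d^{\dim\sigma}$ for $d\gg0$, with $c>0$ independent of $s$. This proves the assertions on dimensions. Finally, let $0<m=\dim M_\sigma<\infty$. For $u,v\in V_\sigma$, the determinant of the commutator of $e^u$ and $e^v$ gives $q^{2m\omega(u,v)}=1$. Thus $V_\sigma$ is isotropic.\sq

\st{Definition 2.4.} The {\it characteristic cycle} $\CC(M)$ consists of the $n$-dimensional cones of Lemma 2.2, with weights $m_\sigma=\dim M_\sigma$.\medskip

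Until Theorem 4.1 is proved, the presentation $M=\hh/I$ is part of the data. For external products, with the product presentation,
$$\CC(M_1\boxtimes M_2)=\CC(M_1)\times\CC(M_2).\eqno(2.5)$$
Indeed, the initial ideal of $I_1\otimes\hh(V_2)+\hh(V_1)\otimes I_2$ contains $\ini I_1\otimes\hh(V_2)+\hh(V_1)\otimes\ini I_2$. Equality follows by counting dimensions on products of finite sets of monomials. For the underlying sets, cf.\ [Gu].

\section{Generic rank.}

The next result is a non-commutative version of the projection formula of Sturmfels and Tevelev [ST].

\st{Theorem 3.1.} {\it Let $M=\hh/I$ be holonomic, $U$ a Lagrangian sublattice, and $\eta:U\to\R$ an injective homomorphism. Then
$$\rk_UM=\sum m_\sigma\,[V:U+V_\sigma],$$
the sum being over the $n$-dimensional cones whose relative interior contains an extension of $\eta$.}

\pf Put $A=\hh(U)$. The rank is finite, since $r$ elements independent over $A$ force growth at least $cr\,d^n$. Let $K$ be the completion of $\Frac A$ for the valuation $\nu(\sum c_ue^u)=\min\{\eta(u):c_u\ne0\}$. Conjugation by any $e^v$ is an isometry of $K$. So $\widehat\hh=K\otimes_A\hh$ is a ring, and $\widehat M=K\otimes_AM=\widehat\hh/KI$ is a module of dimension $\rk_UM$ over $K$. Let $m$ be its generator.

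Each $\xi\in N_\R$ extending $\eta$ defines a valuation $\nu_\xi$ on $\widehat\hh$ and a multiplicative map $\ini_\xi:\widehat\hh\to\hh$. Since $A$ is dense in $K$, we have $\ini_\xi(KI)=\ini_\xi I$. We shall prove that
$$\dim_K\widehat M=\sum\nolimits_{\xi|_U=\eta}\rk_U(\hh/\ini_\xi I).\eqno(3.2)$$

\st{Step 1.} Choose a basis $v_1,\dots,v_n$ of a complement to $U$, and put $y_i=e^{v_i}$. Call a polynomial $\sum_{j=0}^dk_jy_i^j$, with $k_j\in K$ and $k_0k_d\ne0$, {\it pure of slope $s$} if $\nu(k_j)+js$ attains its minimum at both $j=0$ and $j=d$. We use the slope decomposition of difference modules over a complete field with an isometric automorphism [Ke, \S14.4]. It says that a finite-dimensional $K$-space with a bijective semilinear action of $y_i$ is a direct sum of $K$-subspaces indexed by $s\in\R$, the $s$-th one consisting of the vectors killed by a pure polynomial of slope $s$.

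Conjugation by $e^v$ preserves purity and slope, so in $\widehat M$ these subspaces are submodules. Taking $i=1,\dots,n$ in turn, we get
$$\widehat M=\bigoplus\nolimits_{\xi|_U=\eta}\widehat M_\xi,$$
where each vector of $\widehat M_\xi$ is killed, for every $i$, by a pure polynomial in $y_i$ of slope $\xi(v_i)$. Write $m=\sum m_\xi$. Fix $\xi$ and put $J=\Ann m_\xi\subset\widehat\hh$.

\st{Step 2.} We claim that $\ini_\xi J=\ini_\xi I$. One inclusion is clear. If a polynomial in $y_i$ is pure of slope different from $\xi(v_i)$, its $\xi$-initial form comes from a single coefficient. As $\eta$ is injective, this form is a monomial. Now let $a\in J$. Then $am\in\bigoplus_{\xi'\ne\xi}\widehat M_{\xi'}$. Killing the components one after another, we find $b$ with $bam=0$ and with $\ini_\xi b$ a monomial. Hence $\ini_\xi a\in\ini_\xi(KI)$, as required.

\st{Step 3.} Let $p_i\in J$ be a pure polynomial in $y_i$, of slope $\xi(v_i)$ and degree $d_i$. Let $B$, resp.\ $B_0$, be the span over $K$, resp.\ over $A$, of the monomials $y_1^{a_1}\cdots y_n^{a_n}$ with $0\le a_i<d_i$. Division by $p_i$ brings the exponent of $y_i$ into this range. It leaves the other exponents alone and, by purity, does not decrease $\nu_\xi$. So every $a\in\widehat\hh$ is congruent modulo $J$ to some $b\in B$ with $\nu_\xi(b)\ge\nu_\xi(a)$.

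Consequently $\widehat M_\xi=B/(B\cap J)$, and $B_0\to\hh/\ini_\xi J$ is onto. Its kernel is $\ini_\xi(B\cap J)$. Indeed, suppose $a\in J$ and $\ini_\xi a\in B_0$. Reducing $a-\ini_\xi a$ into $B$ produces an element of $B\cap J$ with the same initial form as $a$. Finally, Gaussian elimination gives a $K$-basis of $B\cap J$ whose initial forms are independent over $A$. They form an $A$-basis of $\ini_\xi(B\cap J)$. Thus $\rk_U(\hh/\ini_\xi J)=\dim_K\widehat M_\xi$, and (3.2) follows.

\medskip Suppose that $\xi$ contributes to (3.2) and lies in the relative interior of $\sigma$. Then $\dim\sigma\le n$. The image of $\sigma$ in $\Hom(U,\R)$ contains $\eta$, which lies in no proper rational subspace. Hence $\dim\sigma=n$, $U\cap V_\sigma=0$, and $\xi$ is the only extension of $\eta$ in $\sigma$. By (2.3), its contribution is $m_\sigma[V:U+V_\sigma]$.\sq

\st{Corollary 3.3} (cf.\ [MR]). {\it $\CC(M)$ is balanced, so $\CC(M)\in\LL$.}

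\pf Suppose that $b=\sum_{\sigma\supset\tau}m_\sigma n_\sigma\ne0$ for some wall $\tau$. Take $U$ transversal to $V_\sigma$ for all cones with $m_\sigma\neq0$. Then $U\cap V_\tau=\Z u$. Fix one such $\sigma\supset\tau$. Every vector of $V_\tau\setminus V_\sigma$ lies in a Lagrangian transversal to $V_\sigma$. So for general $U$ we have $\ray{b,u}\ne0$, and $u$ vanishes on no wall whose span differs from that of $\tau$.

Let $\pi:N\to\Hom(U,\Z)$ be the restriction, and let $\eta$ cross $\pi(\tau)$ at a general point. In Theorem 3.1, only the terms with $\sigma\supset\tau$ change. Such a term is present on the side given by the sign of $\ray{n_\sigma,u}$, and
$$[V:U+V_\sigma]=[\Hom(U,\Z):\pi(N_\sigma)]=c\,|\ray{n_\sigma,u}|,$$
with $c>0$ independent of $\sigma$. Thus the sum jumps by $c\ray{b,u}\neq0$. But it equals $\rk_UM$ on both sides.\sq

\section{The index theorem.}

\st{Theorem 4.1.} (i) {\it The cycle $\CC(M)$ does not depend on the presentation of $M$. It is additive in short exact sequences.}

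(ii) {\it Let $M,M'$ be holonomic left modules and $M''$ a holonomic right module. Then the spaces below are finite-dimensional, and}
\begin{align*}
\sum\nolimits_i(-1)^i\dim\Tor_i^\hh(M'',M)&=\CC(M'')\cdot\CC(M),\\
\chi(M,M'):=\sum\nolimits_i(-1)^i\dim\Ext^i_\hh(M,M')&=(-1)^n\,\CC(M)\cdot\CC(M').
\end{align*}

We first express Euler characteristics as generic ranks, which Theorem 3.1 computes. We then construct enough modules to separate Lagrangian cycles.

\st{Proposition 4.2} (cf.\ [Sa]). {\it Let $P$ be holonomic, $U$ a saturated isotropic sublattice, and $\C$ the trivial module over $A=\hh(U)$. Then $\Tor_i^A(\C,P)$ is holonomic over $\hh(U^\perp/U)$. If $U$ is Lagrangian, these spaces are finite-dimensional, and}
$$\sum\nolimits_i(-1)^i\dim\Tor^A_i(\C,P)=\rk_UP.$$

\pf Take a primitive $u\in U$ and put $f=e^u-1$. By induction on the rank of $U$ and the change of rings spectral sequence, it suffices to prove two things. First, $\ker f$ and $P/fP$ are holonomic over $\hh(u^\perp/\Z u)$. Second, for Lagrangian $U$,
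$$\rk_{U/\Z u}(P/fP)-\rk_{U/\Z u}(\ker f)=\rk_UP.\eqno(4.2.1)$$
By the snake lemma we may assume $P$ simple. Choose a basis of $u^\perp$ containing $u$, complete it by a vector $w$ to a basis of $V$, and put $y=e^w$.

Suppose $\ker f\ne0$. Then $P=\bigoplus_ky^k\ker f$ is the decomposition into eigenspaces of $e^u$. So $\ker f$ is simple, has growth $O(d^{n-1})$, and is isomorphic to $P/fP$. Both sides of (4.2.1) vanish.

Suppose now that $f$ is injective. Put $F_d=\hh_dp$, where $p$ generates $P$. The image of $F_d$ in $P/fP$ has dimension at most $\dim F_d-\dim F_{d-1}=O(d^{n-1})$. So $P/fP$ is holonomic by (H2). Let $U$ be Lagrangian. The localization $P_{(f)}$ is torsion-free over the discrete valuation ring $A_{(f)}$. Formula (4.2.1) will follow if it is finitely generated.

We work in the finite-dimensional space $\Frac A\otimes_AP$. Let $Q$ be a finitely generated $A$-submodule which spans it and contains the image of $p$. The primes $f_k=y^{-k}fy^k$ are pairwise distinct. Hence there is $k_0$ such that $Q$ and $e^vQ$ have the same localization at $f_k$, for all $|k|\ge k_0$ and all basis vectors $v$. Consider the lattices
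$$\Lambda_k=(y^kQ)_{(f)}=y^k\,Q_{(f_k)}.$$
For $|k|\ge k_0$ we have $\Lambda_{k+1}=\Lambda_k$, and $e^v\Lambda_k=\Lambda_k$ for $v\in u^\perp$. So there are only finitely many different $\Lambda_k$, and they all lie in some $f^{-j}\Lambda_{k_0}$. This lattice is stable under the $e^v$, $v\in u^\perp$. It therefore contains every $e^vy^kQ$, and hence contains $P_{(f)}$.\sq

\st{Definition 4.3.} Decompose $V_\Q$ into $n$ mutually orthogonal symplectic planes, and let $V_1,\dots,V_n$ be their intersections with $V$. Let $f_i\in\hh(V_i)$ be non-zero elements with at most three terms each. The modules $\hh/\sum\hh f_i$ and $\hh/\sum f_i\hh$ are called {\it elementary}.\medskip

A {\it product cycle} is a cycle $C_1\times\dots\times C_n\in\LL$, where the $C_i$ are tropical 1-cycles in mutually orthogonal rational symplectic planes.

\st{Lemma 4.4.} {\it Elementary modules are holonomic. Their characteristic cycles have the same span as the product cycles. The left and right modules defined by the same $f_i$ are dual to each other and have the same cycle.}

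\pf For $n=1$ we have $\ini_\xi(\hh f)=\hh\ini_\xi f$. So the cycle is the curve $C(f)$ formed by the inner normals to the edges of the Newton polygon of $f$, weighted by lattice length. The same holds on the right. Up to scalars, binomials and trinomials give all effective 1-cycles with at most three rays. These span all 1-cycles. Indeed, fix two lines; any other ray can be cancelled by such a cycle whose remaining rays lie on these lines, and what is left is a combination of the two lines.

In general put $V'=\bigoplus V_i$, with dual lattice $N'\supset N$. The module is induced from an external product over $\hh(V')$. So it is holonomic, and its initial modules are induced as well. Induction multiplies $m_\sigma$ by $[V_\sigma:V'_\sigma]$, and $[V_\sigma:V'_\sigma]\,[N'_\sigma:N_\sigma]=[V:V']$. By (2.5), the cycle in polyvector form is
$$[V:V']\;C(f_1)\times\dots\times C(f_n).$$
Finally, the Koszul complex of the commuting elements $f_i$ is a free resolution, being induced from a tensor product of two-term resolutions. This gives the duality.\sq

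\st{Lemma 4.5.} {\it If $Z\in\LL$ has zero intersection number with all product cycles, then $Z=0$.}

\pf Suppose $m_\sigma\ne0$, and take a rational $v$ in the relative interior of $\sigma$. Choose a rational Lagrangian $L\ni v$ such that $L/\Q v$ meets trivially, in $v^\perp/\Q v$, the image of $\Q\sigma'\cap v^\perp$ for every cone $\sigma'$ of $Z$. Then $L_\R$ meets $Z$ only inside $\R v$. Write $L=\Q v\oplus L'$, and choose a symplectic plane $E_1\ni v$ orthogonal to $L'$. Put $D=E_1\oplus L'=(L')^\perp$, with projection $\pi:D\to E_1$.

Consider the 1-cycle $C_Z=\pi_*(Z\cdot D)$. The only points of $Z\cap D$ over the open ray through $v$ are those of the ray itself. There $D$ meets $\sigma$ transversally, since $\Q\sigma\cap L'=0$. Hence $C_Z\ne0$.

The intersection number of $C_Z$ with the curve of a polygon is the weighted sum of the values of its support function on the rays of $C_Z$. Differences of support functions take arbitrary values on finitely many rays. So $C_Z\cdot C\ne0$ for some 1-cycle $C$ in $E_1$. By the projection formula, $Z\cdot(C\times L')\ne0$. Since $L'$ is a sum of lines in mutually orthogonal planes of $E_1^\perp$, the cycle $C\times L'$ is a product cycle.\sq

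\st{End of proof of Theorem 4.1.} The module $P=M\boxtimes M''$ is holonomic over the torus of $(V\oplus V,\,\omega\oplus-\omega)$. The sublattice $U=\{(v,-v)\}$ is Lagrangian, and $\C\otimes_{\hh(U)}P=M''\otimes_\hh M$. The big torus is free over $\hh(U)$, so the higher Tor groups agree too. By Proposition 4.2, their Euler characteristic is $\rk_UP$.

Now apply Theorem 3.1 and (2.5). Restriction to $U$ sends $(\xi,\xi')$ to $\xi-\xi'$. The index attached to $\sigma\times\sigma'$ is $[V:V_\sigma+V_{\sigma'}]=[N:N_\sigma+N_{\sigma'}]$. We obtain exactly (2.1). This proves the Tor formula, for any choice of presentations.

Its left side is additive and independent of presentations. Letting $M''$ run over the elementary modules, we get (i) from Lemmas 4.4 and 4.5.

By (H3), $\Ext^i(M,M')=\Tor_{n-i}(M^\vee,M')$. It remains to show that $\CC(M^\vee)=\CC(M)$. We claim that duality preserves $\rk_U$, for any holonomic $P$ and any Lagrangian $U$. Put $F=\Frac\hh(U)$, and denote localization by a subscript. The group $V/U\simeq\Z^n$ acts on $\hh_F\otimes_FP_F$ by $h\otimes p\mapsto he^{-v}\otimes e^vp$. The Koszul complex of this action is a free resolution of $P_F$. Its dual is the analogous resolution of $\Hom_F(P_F,F)$, which proves the claim.

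Apply the claim to $M^\vee\boxtimes R$, where $R$ is an elementary left module. The dual is $M\boxtimes R^\vee$, so
$$\CC(M^\vee)\cdot\CC(R)=\CC(M)\cdot\CC(R^\vee)=\CC(M)\cdot\CC(R).$$
Lemma 4.5 completes the proof.\sq

For $z\in\Hom(V,\C^*)$, let $M_z$ be the twist of $M$ by the automorphism $e^v\mapsto z(v)e^v$. It has the same cycle as $M$. The following is a $q$-analogue of the positivity and generic vanishing theorems of [GL].

\st{Corollary 4.6.} {\it The form $\chi$ is symmetric, and $(-1)^n\chi(M,M')\ge0$. For $z$ outside a countable union of hypersurfaces, $\Ext^i(M,M'_z)$ vanishes for $i\ne n$ and has dimension $\CC(M)\cdot\CC(M')$ for $i=n$.}

\pf The first sentence follows from (2.1). The Ext groups are the derived fibers of $M'\boxtimes M^\vee$ over $\hh(U)$, with $U$ the antidiagonal. This module is a countable union of finitely generated $\hh(U)$-modules, each of them flat outside a hypersurface.\sq

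The next statement covers restriction to subtori, summation over a variable and tensor product, since each is a convolution with a holonomic kernel.

\st{Corollary 4.7.} {\it Let $B$ be a holonomic $(\hh(V_1),\hh(V_2))$-bimodule and $M$ a holonomic $\hh(V_2)$-module. Then the modules $\Tor_i(B,M)$ are holonomic, and}
$$\sum\nolimits_i(-1)^i\,\CC(\Tor_i(B,M))=(\mathrm{pr}_1)_*\bigl(\CC(B)\cdot(N_{1,\R}\times\CC(M))\bigr).$$

\pf Holonomicity is Proposition 4.2 for $B\boxtimes M$ and the antidiagonal of $V_2\oplus V_2$. The right side is Lagrangian, because linear Lagrangian relations take Lagrangian subspaces to Lagrangian subspaces. Intersect both sides with $\CC(M'')$, for a holonomic right $\hh(V_1)$-module $M''$. By Theorem 4.1 and the projection formula, both give the Euler characteristic of $M''\otimes^LB\otimes^LM$. Now use Lemmas 4.4 and 4.5.\sq

\st{Example.} Let $\mu_1,\dots,\mu_n$ generate $\Z^r$, and let $\mu:\Z^n\to\Z^r$ be the corresponding map. In the standard torus with generators $x_j,y_j$, let $P$ be defined by the equations
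$$(1-a_jx_j)\,y_j=c_j\,(1-b_jx_j),\qquad a_j,b_j,c_j\in\C^*.$$
They describe a product of ratios of infinite $q$-Pochhammer symbols. For $U=\ker\mu\oplus\operatorname{im}\mu^t$, the complex $\C\otimes^L_{\hh(U)}P$ represents the substitution $x_j=t^{\mu_j}$ followed by Jackson integration in $t$. The Newton polygons are unit squares, so $\CC(P)$ is a sum of $2^n$ coordinate subspaces. The Euler characteristic is therefore
$$\sum\nolimits_{j_1<\dots<j_r}\det(\mu_{j_1},\dots,\mu_{j_r})^2.$$
This number appears in Aomoto's theory for generic parameters, cf.\ [Ao]. Here it holds for all parameters, resonant or not.

\section{The numerical Grothendieck group.}

Let $K_{\rm num}(\hh)$ be the Grothendieck group of holonomic modules modulo the radical of $\chi$.

\st{Theorem 5.1.} (i) {\it The space $\LL$ is spanned by product cycles.}

(ii) {\it The characteristic cycle gives an isomorphism
$$\CC:\;K_{\rm num}(\hh)\otimes\Q\;\stackrel{\sim}{\longrightarrow}\;\LL,$$
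which takes $\chi$ to $(-1)^n$ times the intersection form. The left side is spanned by the classes of elementary modules.}\medskip

By Theorem 4.1 and Lemmas 4.4 and 4.5, the radical of $\chi$ is the kernel of $\CC$. So (ii) follows from (i) and Lemma 4.4. To prove (i), we realize $\LL$ as the top homology of a complex. We show that a symplectic transvection changes a cycle only by a sum of products. Thus the symplectic group acts trivially on $\LL$ modulo products. Group homology then shows that $\LL$ has no coinvariants.

Let $E$ be a symplectic $\Q$-vector space of dimension $2n$, and $G=Sp(E)$, regarded as a discrete group. For a subspace $D\subset E$, let $C(D)$ be the $\Q$-span of the oriented rational polyhedral cones of full dimension in $D_\R$, modulo subdivision and change of orientation. Cones may contain lines. We use the usual boundary operator, with the sign chosen so that $\partial[\R_+v]=[0]$. For isotropic $D$, let $F_D\subset\bigwedge^nE$ be the sum of the lines $\bigwedge^nL$ over all Lagrangians $L\supset D$. Put
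$$\cc_k(E)=\bigoplus\nolimits_{D\ {\rm isotropic},\ \dim D=k}C(D)\otimes F_D.$$
This is a complex of $G$-modules, since $F_D\subset F_{D'}$ for $D'\subset D$. It is a polyhedral analogue of the complexes of Ronan and Smith [RS]. Its top homology is the space $\LL(E)$ of Lagrangian cycles. Its bottom term $\cc_0=F_0$ is the $n$-th fundamental representation of $G$.

For cones with independent spans put $([\sigma]\otimes a)\times([\tau]\otimes b)=[\sigma+\tau]\otimes(a\wedge b)$. This product obeys the Leibniz rule. We write $\ray v=[\R_+v]\otimes v$.

Fix $e\ne0$ in $E$ and a non-zero multiple $\lambda$ of the functional $\omega(e,\cdot)$.

\st{Lemma 5.2.} {\it Every cycle $Z\in\cc_k(E)$, $k\ge1$, can be written as
$$Z=Z_0+\sum\nolimits_j\ray{v_j}\times S_j.$$
Here $Z_0\in\cc_k(E)$ is supported in $e^\perp$, $\lambda(v_j)=\eps_j=\pm1$, and $S_j$ is a cycle in $\cc_{k-1}(E_j)$, where $E_j=e^\perp\cap v_j^\perp$.}

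\pf Write $Z=\sum[\sigma]\otimes z_\sigma$ on a simplicial fan, each cone of which lies on one side of $e^\perp$. Let $Z_0$ be the part inside $e^\perp$. Call a non-zero cone $\tau$ of the fan {\it bounded} if none of its rays lies in $e^\perp$. For such $\tau$ choose a rational $v_\tau\in\tau$ with $\lambda(v_\tau)=\eps_\tau=\pm1$. For $\sigma\not\subset e^\perp$ we have the Brianchon--Gram identity
$$[\sigma]=\sum\nolimits_{\tau\subset\sigma\ \rm bounded}(-1)^{\dim\tau-1}\,\bigl[(\sigma+\R\tau)\cap\{\eps_\tau\lambda\ge0\}\bigr].$$
To check it, expand a general point of $\R\sigma$, on the same side of $e^\perp$ as $\sigma$, in the generators of $\sigma$. If a generator lying in $e^\perp$ has a negative coefficient, both sides vanish at this point. Otherwise, the generators with negative coefficient form a proper subset $J_0$ of those outside $e^\perp$. The right side is then $\sum(-1)^{|J|-1}$, over the non-empty sets $J\supset J_0$ of such generators. This is $1$ if $J_0$ is empty, and $0$ otherwise.

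For bounded $\tau$, the star $\sum_{\sigma\supset\tau}[\sigma+\R\tau]\otimes z_\sigma$ is a cycle, because $Z$ is one. Put $v=v_\tau$ and $E_\tau=e^\perp\cap v^\perp$. The cones of the star contain $\R v$ and lie in $v^\perp=\Q v\oplus E_\tau$. Moreover, every Lagrangian containing $v$ is the sum of $\Q v$ and a Lagrangian of $E_\tau$. So the star equals $([\R v]\otimes v)\times S_\tau$ for a cycle $S_\tau\in\cc_{k-1}(E_\tau)$. Its half $\eps_\tau\lambda\ge0$ is $\ray v\times S_\tau$. Summing the identity over $\sigma$ proves the lemma.\sq

Let $T$ be the transvection $x\mapsto x+\lambda(x)e$.

\st{Lemma 5.3.} {\it In the notation of Lemma 5.2, put
$$Y_j=\ray{v_j+\eps_je}-\ray{v_j}-\eps_j\ray e.$$
Then $Y_j$ is a 1-cycle in the plane $E_j^\perp$, and $TZ-Z-\sum_jY_j\times S_j$ is a boundary in $\cc_\bullet(E)$. In particular, it is zero for $k=n$.}

\pf Clearly $\partial Y_j=0$. Let $\iota$ be contraction with $\lambda$, so that $T$ acts on polyvectors by $a\mapsto a+e\wedge\iota a$. As $T$ fixes $e^\perp$ pointwise,
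$$TZ-Z-\sum Y_j\times S_j=e\wedge\iota Z_0+\sum\eps_j\ray e\times S_j.\eqno(5.3.1)$$
From $\partial Z=0$ we get $\partial Z_0=-\sum v_j\wedge S_j$, and hence $\partial(\iota Z_0)=-\sum\eps_jS_j$.

Let $D\subset e^\perp$ be isotropic, and let $L\supset D$ be Lagrangian. If $e\in L$, then $\iota$ kills $\bigwedge^nL$. If not, then $e\wedge\iota\bigwedge^nL$ is the determinant of the Lagrangian $(L\cap e^\perp)+\Q e$, which contains $D+\Q e$. Therefore $\iota Z_0$ involves only cones whose span does not contain $e$, and $\ray e\times\iota Z_0$ is a well-defined element of $\cc_{k+1}(E)$. By the Leibniz rule, its boundary is the right side of (5.3.1).\sq

\st{Lemma 5.4.} {\it $H_i(G,\cc_k(E))=0$ for all $i\geq0$ and $k\ge1$.}

\pf By Witt's theorem and Shapiro's lemma, this group is $H_i(\mathsf P,C(D)\otimes F_D)$, where $\mathsf P$ is the stabilizer of one isotropic $D$ of dimension $k$. The unipotent radical $\mathsf U$ acts trivially on $C(D)\otimes F_D$. Let $z$ be the central element $(2,1)$ of the Levi factor $GL(D)\times Sp(D^\perp/D)$. It acts on $C(D)\otimes F_D$ by $2^k$. On $H_j(\mathsf U,\Q)=H_j(\operatorname{Lie}\mathsf U,\Q)$ it is diagonalizable, with eigenvalues $2^a$, $a\ge0$. So $z-1$ is invertible on $H_j(\mathsf U,C(D)\otimes F_D)$. A central element acts trivially on group homology. Hence the $E^2$-term of the Hochschild--Serre spectral sequence vanishes.\sq

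\st{End of proof of Theorem 5.1.} We show by induction on $n\ge1$ that $\cc_\bullet(E)$ is exact in degrees $<n$, and that $\LL(E)$ is spanned by products. Exactness in degree $0$ is clear, since $F_0$ is the sum of the $F_D$ over all lines $D$. For $n=1$ there is nothing more to prove.

Let $n\ge2$ and $1\le k\le n$, and suppose that $\cc_\bullet(E)$ is exact in degrees $<k$. Writing $\mathcal Z_k$ for the cycles, we have an exact sequence
$$0\to\mathcal Z_k\to\cc_k\to\dots\to\cc_1\to F_0\to0.$$
By Lemma 5.4 and Theorem A.1,
$$H_0(G,\mathcal Z_k)\simeq H_k(G,F_0)=0.\eqno(5.5)$$

If $k<n$, the cycles $S_j$ of Lemma 5.2 are boundaries, by induction on $n$. So are the $Y_j\times S_j$. Transvections generate $G$, so Lemma 5.3 shows that $G$ acts trivially on $H_k(\cc_\bullet(E))$. This is a quotient of $\mathcal Z_k$, and it vanishes by (5.5). We can therefore increase $k$.

If $k=n$, the $S_j$ are sums of products by induction, and so are the $Y_j\times S_j$. By Lemma 5.3, $G$ acts trivially on the quotient of $\LL(E)=\mathcal Z_n$ by the span of the products. This quotient vanishes by (5.5).\sq

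\st{Remarks.} 1) Part (i) has a commutative consequence. Every Lagrangian tropical cycle is a rational combination of tropicalizations of Lagrangian subvarieties of $\Hom(V,\C^*)$, namely of preimages of products of curves under isogenies.

2) The theorem concerns rational combinations. We do not determine which effective cycles come from a single module.

\section{Locally finite modules.}

Fix a Lagrangian sublattice $X\subset V$ and put $\mathcal A=\hh(X)$. Let $[X^\perp]\in\LL$ be the annihilator of $X$ in $N_\R$, with weight one. The category $\mathcal M(\hh,\mathcal A)$ of [BEG] consists of the finitely generated modules on which $\mathcal A$ acts locally finitely. Such modules are holonomic.

\st{Proposition 6.1.} {\it Let $M\ne0$ be holonomic.}

(i) {\it $\CC(M)\ne0$.}

(ii) {\it $M\in\mathcal M(\hh,\mathcal A)$ if and only if $\CC(M)=\ell\,[X^\perp]$ for some $\ell$. In that case $\ell$ is the length of $M$.}

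\pf Choose a saturated $X_1\subset X$ of maximal rank such that $M$ is not a torsion $\hh(X_1)$-module. Choose a Lagrangian $U=X_1\oplus Y_1$ with $U\cap X=X_1$. We claim that $\rk_UM>0$.

Put $F=\Frac\hh(X_1)$. By maximality, the commutative $F$-algebra $\mathcal A_F$ acts locally finitely on $M_F\ne0$. So some $m\ne0$ is killed by a maximal ideal $\mathfrak m\subset\mathcal A_F$. For $0\ne y\in Y_1$, pick $x\in X$ with $\omega(y,x)\ne0$. Conjugation by $e^y$ is $F$-linear and multiplies $e^x$ by $q^{2\omega(y,x)}$. It cannot preserve $\mathfrak m$, since it would then preserve the norm of $e^x$ in the residue field. Hence the vectors $e^ym$, $y\in Y_1$, are killed by distinct maximal ideals. They are independent over $F$, and the claim follows.

Theorem 3.1 now gives (i). If $\CC(M)$ is supported on $X^\perp$, it also forces $U\cap X=0$. Then $X_1=0$, so $\mathcal A$ acts locally finitely. Conversely, the simple objects of $\mathcal M(\hh,\mathcal A)$ are induced from characters of $\mathcal A$, cf.\ [BEG, 2.5]. By Definition 2.4 each has cycle $[X^\perp]$, and additivity completes the proof.\sq

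\st{Remark.} Thus $\mathcal M(\hh,\mathcal A)$ accounts for one line in the infinite-dimensional space $K_{\rm num}(\hh)\otimes\Q$. Suppose a Weyl group $W$ acts on $V$, as in [BEG, \S3]. Induction from $\hh$ to $\hh[W]$ replaces a cycle by the sum of its $W$-translates. So, by Theorem 5.1, the cycles of holonomic $\hh[W]$-modules span $\LL^W$. The Euler forms of $\hh[W]$ and of the double-affine Hecke algebra are not treated here.

\section*{Appendix: Homology of reductive groups over $\Q$.}

Let $G$ be a split connected reductive group over $\Q$, and $\Pi_\lambda$ its irreducible representation with highest weight $\lambda$. If $\lambda$ is a rational combination of simple roots, let $r(\lambda)$ be the number of them that occur. Otherwise put $r(\lambda)=\infty$. For $G=Sp_{2n}$ we have $r(\lambda)=n$ for every dominant $\lambda\ne0$. The homology of $G(\Q)$ has been studied by automorphic methods, cf.\ [BY]. In the range we need there is an algebraic argument.

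\st{Theorem A.1.} {\it If $\lambda\ne0$, then $H_i(G(\Q),\Pi_\lambda)=0$ for all $i\le r(\lambda)$.}

\pf If $r(\lambda)=\infty$, a central element acts by a scalar different from $1$, and all the homology vanishes. This includes the case of a torus. We proceed by induction on the semisimple rank. Let $\Sigma$ be the set of simple roots occurring in $\lambda$, and $r=|\Sigma|\ge1$. As $\lambda$ is dominant, $\Sigma$ is a union of components of the Dynkin diagram.

The group $G(\Q)$ acts on the building of type $\Sigma$. By the Solomon--Tits theorem [So], its chain complex gives an exact sequence
$$0\to\mathrm{St}\to B_{r-1}\to\dots\to B_0\to\Q\to0.$$
Here each $B_k$ is a sum of modules $\Q[G(\Q)/\mathsf P(\Q)]$, for proper parabolics $\mathsf P$, and $\mathrm{St}$ is generated by the class $\mathsf A$ of the standard apartment. It therefore suffices to prove that $H_i(\mathsf P(\Q),\Pi_\lambda)=0$ for $i\le r$, and that $H_0(G(\Q),\mathrm{St}\otimes\Pi_\lambda)=0$.

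\st{Step 1.} Write $\mathsf P=\mathsf{LU}$. After conjugation, $\mathfrak u=\operatorname{Lie}\mathsf U$ is spanned by negative root spaces. The homology of $\mathsf U(\Q)$ with algebraic coefficients is that of $\mathfrak u$, see [Pi]. So Kostant's theorem [Kos] gives
$$H_j(\mathsf U(\Q),\Pi_\lambda)=\bigoplus\nolimits_w\Pi^{\mathsf L}_{\mu_w},\qquad\mu_w=w(\lambda+\rho)-\rho,$$
where $w$ runs over the minimal coset representatives of length $j$. We have $\mu_w\ne0$, since $\lambda+\rho$ is not conjugate to $\rho$. The difference $\lambda-\mu_w$ involves at most $j$ simple roots. Hence $r(\mu_w)\ge r-j$, the left side being computed for $\mathsf L$. By induction, $H_p(\mathsf L(\Q),\Pi^{\mathsf L}_{\mu_w})=0$ for $p+j\le r$. The Hochschild--Serre spectral sequence gives the first vanishing.

\st{Step 2.} An invariant functional on $\mathrm{St}\otimes\Pi_\lambda$ is determined by its restriction $\phi$ to $\mathsf A\otimes\Pi_\lambda$, and $\phi$ is invariant under the maximal torus. Take $\alpha\in\Sigma$ and the corresponding homomorphism $SL_2\to G$. Let $c$ be the part of $\mathsf A$ on the positive side of the wall of $\alpha$. It is fixed by the upper triangular subgroup of $SL_2(\Q)$, and $\mathsf A=c-s_\alpha c$. So $\mathsf A$ is the image of $[\infty]-[0]$ under an $SL_2(\Q)$-equivariant map $\Q[\mathbb P^1(\Q)]\to B_{r-1}$.

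Let $g\in SL_2(\Q)$ permute the vectors $x,\,y,\,-x-y$ cyclically, where $x,y$ is the standard basis. Then $(1+g+g^2)\mathsf A=0$, and hence $\phi\circ(1+g+g^2)=0$. Decompose $\Pi_\lambda$ into $SL_2$-modules $\operatorname{Sym}^d$. By torus invariance, $\phi$ vanishes on those with $d$ odd. On $\operatorname{Sym}^{2k}$ it is a multiple of the coefficient of $x^ky^k$. This coefficient is non-zero in
$$(1+g+g^2)\,x^{2k}=x^{2k}+y^{2k}+(x+y)^{2k}.$$
Therefore $\phi=0$.\sq

\end{document}
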